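\documentclass{amsart}
\usepackage[a4paper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Lb}{\overline{L}}
\newcommand{\Spa}{\mathrm{Spa}}
\newcommand{\Spd}{\mathrm{Spd}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\BdR}{B_{\mathrm{dR}}^+}

\begin{document}

\title{A converse to tilting and local anabelian geometry via Sen theory}
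\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two non-archimedean fields over $\Q_p$ have isomorphic diamonds only if they are isomorphic, or are both perfectoid with isomorphic tilts. More generally, a morphism between such diamonds is a Frobenius twist of a field embedding unless it kills all wild ramification. We also show that every non-perfectoid field is determined functorially by its absolute Galois group together with a rough knowledge of its ramification. No assumption is made on the value group or on the residue field.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a non-archimedean field over $\Q_p$, by which we mean an extension of $\Q_p$ that is complete for a real valuation $v$ extending the $p$-adic one. Let $C=C_K$ be the completion of an algebraic closure $\Kb$, and let $G_K$ be the absolute Galois group. Sen theory studies the semilinear representations of $G_K$ over $C$. These are the v-vector bundles on the diamond
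\[
\Spd(K)=\Spa(C^\flat)/G_K .
\]
When $K$ is discretely valued with perfect residue field, Ansch\"utz--Heuer--Le Bras \cite{AHLB} describe them by means of the Hodge--Tate stacks of the rings of integers of the finite extensions of $K$.

The diamond and its v-site are objects of characteristic $p$. The structure sheaf and the Hodge--Tate stacks, on the other hand, are defined in terms of the field. Whether they really are additional data depends on the following question.

\begin{question}\label{q:main}
How much of $K$ does the diamond $\Spd(K)$ remember?
\end{question}

If $K$ is perfectoid, the diamond remembers exactly the tilt $K^\flat$. Our first main result says that in all other cases it remembers everything. Recall that every diamond has an absolute Frobenius automorphism $\varphi$, which commutes with all morphisms.

\begin{theorem}\label{t:iso}
Let $K$ and $L$ be non-archimedean fields over $\Q_p$, not both perfectoid. Then the map
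\[
\Z\times\mathrm{Isom}(K,L)\to\mathrm{Isom}(\Spd(L),\Spd(K)),\qquad (n,j)\mapsto\varphi^n\circ\Spd(j)
\]
is bijective. Consequently, two non-archimedean fields over $\Q_p$ have isomorphic diamonds if and only if they are isomorphic, or are both perfectoid with isomorphic tilts.
\end{theorem}

In particular, the Hodge--Tate stacks in \cite{AHLB} are invariants of the bare diamond. Since $\O_{C^\flat}=\varprojlim_{x\mapsto x^p}\O_{\Kb}/p$, the theorem also has an elementary consequence: a non-perfectoid field is determined by the action of $G_K$ on the $\mathbb F_p$-algebra $\O_{\Kb}/p$.

\subsection{The perspective of diamonds}
The known full faithfulness theorem for the functor $X\mapsto X^\diamond$ is a relative one. It concerns seminormal rigid spaces over $K$ and morphisms over $\Spd(K)$ (\cite[Theorem 8.2.3]{KL}, \cite[Proposition 10.2.3]{SW}). For $K$ finite over $\Q_p$, the structure morphism can be recovered up to Frobenius, because $G_K$ has only one finite orbit on the closed points of the Fargues--Fontaine curve \cite[\S10.1]{FF}.

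For general $K$ there can be many fixed points. For instance, if $K$ is the completion of $\mathbb C_p(T)$ for the Gauss norm, then every untilt of $\mathbb C_p^\flat$ in characteristic $0$ gives a morphism $\Spd(K)\to\Spd(\Q_p)$. Our second main result shows that, up to an extension without wild ramification, all unexpected morphisms arise from a perfectoid field in this way.

To state it, we define the \emph{logarithmic different} of a finite extension $M'|M$ of non-archimedean fields as
\[
\delta(M'|M):=\inf_{x\in M'^\times}\big(v(\Tr_{M'|M}\,x)-v(x)\big).
\]
We call an algebraic extension of $M$ \emph{almost tame} if $\delta(M'|M)=0$ for all its finite subextensions $M'$. Over a discretely valued field, this just means tamely ramified.

\begin{theorem}\label{t:hom}
Let $K$ and $L$ be non-archimedean fields over $\Q_p$ and let $f\colon\Spd(L)\to\Spd(K)$ be any morphism of diamonds. Then at least one of the following holds.
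\begin{enumerate}
\item We have $f=\varphi^n\circ\Spd(j)$ for a unique $n\in\Z$ and a unique continuous embedding $j\colon K\to L$.
\item There is an almost tame Galois extension $M|L$ such that $\Spd(\widehat M)\to\Spd(L)\to\Spd(K)$ factors through $\Spd(C_K)$.
\end{enumerate}
If $L$ is discretely valued, with arbitrary residue field, then \textup{(1)} always holds.
\end{theorem}

Applying these results to residue fields, we can dispense with the structure morphism for rigid spaces as well.

\begin{theorem}\label{t:rigid}
Let $X$ be a rigid space over $K$, let $Y$ be a connected seminormal rigid space over $L$, and let $f\colon Y^\diamond\to X^\diamond$ be a morphism of diamonds. Assume either that $L$ is discretely valued, or that $f$ is an isomorphism and $\dim Y>0$. Then $f=\varphi^n\circ g^\diamond$ for a unique $n\in\Z$ and a unique morphism of adic spaces $g\colon Y\to X$.
\end{theorem}

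\subsection{The perspective of anabelian geometry}
One can go further than Question \ref{q:main} and forget $C^\flat$ too. The group $G_K$ alone does not determine $K$, even for finite extensions of $\Q_p$ \cite{JR}. For such fields, Mochizuki \cite{Mochizuki} proved that an isomorphism of Galois groups comes from an isomorphism of fields as soon as it respects the upper ramification filtrations. Abrashkin \cite{Abr1,Abr2} obtained analogues for local fields of characteristic $p$ and for higher local fields. Murotani \cite{Murotani} studied discretely valued fields with perfect residue field, and gave criteria for geometricity when the residue field is algebraic over $\mathbb F_p$.

We prove a theorem of this kind for every non-perfectoid field, under a much weaker hypothesis on the isomorphism. An \emph{open step} in $G_K$ is a pair $U'\subseteq U$ of open subgroups such that $U'$ is normal of index $p$ in $U$. Its logarithmic different $\delta_K(U/U'):=\delta(C^{U'}|C^U)$ lies in $[0,1]$. We define the \emph{distortion} of an isomorphism of profinite groups $\alpha\colon G_K\to G_L$ as
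\[
\mathrm{dist}(\alpha):=\sup_{U'\subseteq U}\big|\delta_K(U/U')-\delta_L(\alpha U/\alpha U')\big|\in[0,1],
\]
where the supremum is over all open steps. Isomorphisms of fields have distortion $0$.

\begin{theorem}\label{t:anab}
Let $K$ and $L$ be non-archimedean fields over $\Q_p$, with $K$ not perfectoid. Let $\alpha\colon G_K\to G_L$ be an isomorphism with $\mathrm{dist}(\alpha)<1$. Then there is a unique isomorphism of valued fields $\iota\colon C_K\to C_L$ such that $\alpha(\sigma)=\iota\sigma\iota^{-1}$ for all $\sigma\in G_K$. It restricts to an isomorphism $K\cong L$.
\end{theorem}

Thus the distortion only takes the values $0$ and $1$. The theorem applies, for example, to the completion of any algebraic extension of $\Q_p$ that is not deeply ramified, and to the completed residue field of any point of type $2$ or $3$ on a curve over $\mathbb C_p$.

Perfectoid fields have to be excluded. For them $\delta$ vanishes identically, and all untilts of a given field have the same Galois group, although they need not be isomorphic. Note that, unlike Theorem \ref{t:hom}, Theorem \ref{t:anab} treats only isomorphisms.

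\subsection{A common approach via Sen theory}
All these results rest on the simplest Sen operators, those of additive characters $\psi\colon H\to\Z_p$ of closed subgroups $H\subseteq G_K$. The Sen operator of $\psi$ is its class in $H^1(H,C)$, and this space carries a natural seminorm. We show in Proposition \ref{p:sen} that
\[
\text{valuation of the class of }\psi\;=\;\#\{\text{layers of the tower cut out by }\psi\text{ with }\delta<\tfrac12\}+O(1).
\]
The error is at most $3$, whatever $K$ and $H$ are. This uniformity is what lets us work without class field theory.

For Theorem \ref{t:hom}, we observe that a morphism of diamonds gives a second Galois-invariant point on the Fargues--Fontaine curve of $C_L^\flat$. If the two points are different, then the period $t$ of the second point does not vanish at the first. Dividing by it trivialises all Kummer classes coming from $K$, and the formula above turns this into almost tameness.

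For Theorem \ref{t:anab}, the formula shows that $\alpha$ preserves the proportionality of two Sen operators, and preserves the absolute value of their ratio up to a bounded factor. We then show that matching up these ratios defines an isomorphism of fields.

\begin{remark}
Several ingredients are adapted from earlier work. The link between normalised traces, ramification and the cohomology of $C$ is due to Tate and Sen \cite{Tate,Sen}. It has been developed for general valuation fields by He \cite{He}, whose results we shall not need. Proposition \ref{p:hyodo} is due to Hyodo \cite{Hyodo} for discrete valuations. Mochizuki's proof also goes through the Galois module $C$. Our way of showing that an equivariant additive map on $C$ is multiplicative is modelled on Fontaine's proof \cite{Fontaine} that such maps are scalars when $K$ is finite over $\Q_p$. Lemma \ref{l:colmez} is Colmez' approximation trick \cite{Colmez}. Recovering a field from dependence relations is in the spirit of Bogomolov--Tschinkel \cite{BT}.
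\end{remark}

\subsection{Plan of the paper}
In Section \ref{s:ram} we study how ramification grows in towers over an arbitrary base field. Section \ref{s:coh} relates this growth to Galois cohomology. Theorems \ref{t:iso}, \ref{t:hom} and \ref{t:rigid} are proved in Section \ref{s:diam}, and Theorem \ref{t:anab} in Section \ref{s:anab}.

\subsection*{Notations}
\begin{enumerate}
\item Valuations are normalised by $v(p)=1$. Homomorphisms between non-archimedean fields, characters and cocycles are continuous.
\item We write $G=G_K$. For a closed subgroup $H\subseteq G$, the field $C^H$ is the completion of $\Kb^H$ and has absolute Galois group $H$. We use Ax' theorem \cite{Ax} in the following form, noting that $p/(p-1)^2\le2$. If $x\in C$ satisfies $v(\sigma x-x)\ge r$ for all $\sigma\in H$, then there is $y\in\Kb^H$ with $v(x-y)\ge r-2$.
\item We fix a $G$-equivariant homomorphism $\log\colon C^\times\to C$ extending the logarithm on $1+\m_C$. It exists because $C^\times=\Kb^\times\cdot(1+\m_C)$ and $\Kb^\times\otimes\Q$ is a semisimple $\Q[G]$-module.
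\item We fix a system $\epsilon=(1,\zeta_p,\dots)\in C^\flat$ of primitive roots of unity and put $t=\log[\epsilon]\in\BdR=\BdR(C)$. The cyclotomic character is $\chi$.
\item For a function $c\colon H\to C$ we put $v_H(c):=\inf_{\sigma\in H}v(c(\sigma))$. For a character $\eta\colon H\to\Z_p^\times$ and $a\in C$, we write $\partial_\eta a$ for the cocycle $\sigma\mapsto\eta(\sigma)\sigma(a)-a$. We omit $\eta$ if it is trivial.
\end{enumerate}

\section{Ramification in towers}\label{s:ram}

\subsection{Recollections on the logarithmic different}
Let $H\subseteq G$ be closed and let $H'\subseteq H$ be open. We put
\[
\delta(H/H'):=\delta(C^{H'}|C^H)=\inf\{-v(y)\mid y\in C^{H'},\ \Tr\,y=1\}.
\]
This lies between $0$ and $v([H:H'])$. The pair $H'\subseteq H$ is a \emph{step} if $H'$ is normal of index $p$. For a closed normal subgroup $N\subseteq H$, we write $\delta(H/N)=0$ to mean that $\delta(H/U)=0$ for all open subgroups $U\subseteq H$ containing $N$.

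\begin{lemma}\label{l:basic}
Let $H\subseteq G$ be closed and let $H''\subseteq H'\subseteq H$ be open in $H$.
\begin{enumerate}
\item We have $\delta(H/H'')=\delta(H/H')+\delta(H'/H'')$.
\item If $H'$ is normal in $H$ and $J\subseteq H$ is closed, then $\delta(J/J\cap H')\le\delta(H/H')$.
\item If $\delta(H/H')<\nu$, then $H\cap H'V=H'$ and $\delta(HV/H'V)<\nu$ for all sufficiently small open normal subgroups $V\subseteq G$.
\item If $N'\subseteq N$ are closed normal subgroups of $H$ with $\delta(H/N)=\delta(N/N')=0$, then $\delta(H/N')=0$.
\item For $N\subseteq H$ closed and normal, $\delta(H/N)=0$ if and only if $\delta(U/U')=0$ for all steps with $N\subseteq U'$ and $U$ open in $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the inequality $\ge$ follows from transitivity of the trace. For $\le$, multiply two elements of relative trace $1$.

For (2), an element of trace $1$ for $JH'/H'$ also has trace $1$ for $J/J\cap H'$, and $\delta(JH'/H')\le\delta(H/H')$ by (1).

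For (3), by density there is $y\in\Kb^{H'}$ with trace $1$ and $v(y)>-\nu$. Any $V$ that fixes $y$ and satisfies $V\cap H\subseteq H'$ will do.

In (4) we may assume that $H=G$. Let $U\supseteq N'$ be open and let $\nu>0$. By (3) there is $V\subseteq U$ with $\delta(NV/(N\cap U)V)<\nu$. Since $\delta(G/NV)=0$, part (1) gives $\delta(G/U)\le\delta(G/(N\cap U)V)<\nu$.

Finally, (5) follows from (1) by passing to Sylow $p$-subgroups of the finite quotients of $H/N$, since $\delta$ vanishes when the index is prime to $p$.
\end{proof}

\begin{lemma}\label{l:break}
Let $M'|M$ be cyclic of degree $p$ with generator $\sigma$, and assume $\zeta_p\in M$. Then $\delta(M'|M)=(p-1)b$, where
\[
b:=\inf_{x\in M'^\times}\big(v(\sigma x-x)-v(x)\big).
\]
\end{lemma}

\begin{proof}
A Kummer generator shows that $(p-1)b\le1$. As $\Tr\equiv(\sigma-1)^{p-1}$ modulo $p\Z[\sigma]$, we get $\delta\ge(p-1)b$.

Conversely, let $x\in M'\setminus M$ have minimal polynomial $P$. By Euler's formula, $x^{p-1}/P'(x)$ has trace $1$. The elements $\sigma^ix-x$ for $0<i<p$ all have the same valuation, since each $\sigma^i$ is a generator. Hence $\delta\le(p-1)(v(\sigma x-x)-v(x))$.
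\end{proof}

\subsection{Hyodo's inequality for arbitrary valuations}
The proof of the next proposition uses no structure theory of valued fields. In particular, it applies to extensions with defect.

\begin{proposition}\label{p:hyodo}
Let $M_2|M_0$ be a cyclic extension of degree $p^2$ of non-archimedean fields over $\Q_p$, with intermediate field $M_1$. Put $d=\delta(M_1|M_0)$ and $d'=\delta(M_2|M_1)$. Then
\[
d'\ \ge\ \min\Big(\big(p-1+\tfrac1p\big)d,\ 1-\tfrac{1-d}{p}\Big)\ \ge\ \min\Big(\tfrac{3d}{2},\ \tfrac{1+d}{2}\Big).
\]
\end{proposition}

\begin{proof}
By Lemma \ref{l:basic}.(1), adjoining $\zeta=\zeta_p$ changes neither $d$ nor $d'$. So we may assume that $\zeta\in M_0$, and also that $d'<1$. Let $\sigma$ generate the Galois group, and put
\[
\tau=\sigma^p,\qquad \lambda=v(\zeta-1)=\tfrac1{p-1},\qquad b=\lambda d,\qquad b'=\lambda d'.
\]
Let $\nu>0$ be so small that $r:=\lambda-b'-\nu>0$.

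We first construct a Kummer generator of $M_2|M_1$ close to $1$. Choose $y\in M_2$ with $\Tr_{M_2|M_1}y=1$ and $v(y)\ge-d'-\nu$. Set
\[
w=\prod_{i=2}^{p-1}(\tau-\zeta^i)\,y .
\]
By Lemma \ref{l:break}, each factor raises valuations by at least $b'$, so $v(w)\ge-b'-\nu$. Moreover $(\tau-\zeta)w=\Tr\,y=1$. Therefore the element $x:=(\tau-1)w=1+(\zeta-1)w$ satisfies
\[
\tau x=\zeta x,\qquad v(x-1)\ge r.
\]
Thus $x^p\in M_1$, and $v(x^p-1)\ge pr$ because $r\le\lambda$.

The element $u:=\sigma(x)/x$ lies in $M_1$, and $N_{M_1|M_0}(u)=\tau(x)/x=\zeta$. By Lemma \ref{l:break},
\[
v(u^p-1)=v\big((\sigma-1)(x^p-1)\big)\ge pr+b .
\]
After multiplying $u$ by a power of $\zeta$, which does not change its norm, we therefore have $u=1+z$ with $v(z)\ge s:=r+b/p$.

Expanding the norm and grouping the monomials into Galois orbits, we obtain
\[
\zeta=1+N_{M_1|M_0}(z)+\Tr_{M_1|M_0}(z')\qquad\text{with }v(z')\ge s.
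\]
Hence $\lambda\ge\min(ps,s+d)$. Letting $\nu\to0$, the same inequality holds with $s=\lambda-b'+b/p$. The case $ps\le\lambda$ reads $d'\ge1-(1-d)/p$, and the case $s+d\le\lambda$ reads $d'\ge(p-1+1/p)d$.
\end{proof}

We apply this to the following towers, which include $\Z_p$-extensions and Kummer towers. Let $H\subseteq G$ be closed, let $\eta\colon H\to1+p^2\Z_p$ be a character, and let $c\colon H\to\Z_p(\eta)$ be a cocycle, so that $c(\sigma\tau)=c(\sigma)+\eta(\sigma)c(\tau)$. The sets $H_m:=c^{-1}(p^m\Z_p)$ are open subgroups of $H$. We put
\[
d_m:=\delta(H_m/H_{m+1})\in[0,1].
\]

\begin{definition}
The \emph{level} of $c$ is $n_H(c):=\#\{m\ge0\mid d_m<\frac12\}\in\Z_{\ge0}\cup\{\infty\}$. It satisfies $n_H(pc)=n_H(c)+1$, and we use this rule to extend it to cocycles with values in $\Q_p(\eta)$.
\end{definition}

\begin{corollary}\label{c:tower}
The sequence $(d_m)$ is non-decreasing. If $n_H(c)=\infty$, then all $d_m$ vanish. If $n=n_H(c)$ is finite, then
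\[
\sum_{m<n}d_m\le\tfrac32,\qquad\sum_{m\ge n}(1-d_m)\le1,
\]
and $n_U(c)$ is finite for every open subgroup $U\subseteq H$. For $\nu>0$, the number of $m$ with $\nu\le d_m\le1-\nu$ is bounded in terms of $\nu$ alone.
\end{corollary}

\begin{proof}
The map $p^{-m}c\colon H_m\to\Z/p^2$ is a homomorphism with kernel $H_{m+2}$. It is surjective if $d_m>0$. By Proposition \ref{p:hyodo}, we thus have $d_{m+1}\ge\frac32d_m$ if $d_m\le\frac12$, and $1-d_{m+1}\le\frac12(1-d_m)$ if $d_m\ge\frac12$. This gives everything except the claim about $U$.

For that claim, note that the level is finite if and only if $\delta(H/H_m)$ is unbounded, and that $\delta(U/U\cap H_m)\ge\delta(H/H_m)-\delta(H/U)$.
\end{proof}

\subsection{A criterion for perfectoid fields}
The equivalence of the first two conditions below is the classical one of Coates--Greenberg and Gabber--Ramero. We need the third.

\begin{proposition}\label{p:perf}
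For $H\subseteq G$ closed and $M=C^H$, the following are equivalent.
\begin{enumerate}
\item The field $M$ is perfectoid.
\item We have $\delta(M'|M)=0$ for all finite extensions $M'|M$.
\item We have $\sup\delta(U/U')<1$, the supremum being over the steps with $U$ open in $H$.
\item The field $M(\zeta_{p^2})$ is perfectoid.
\end{enumerate}
\end{proposition}

\begin{proof}
The implication (1)$\Rightarrow$(2) is almost purity for fields \cite[\S6.6]{GR}, and (2)$\Rightarrow$(3) is clear.

(2)$\Rightarrow$(1). Let $0\neq x\in\O_M$ and let $z^p=x$. Choose $y\in M(z)$ of trace $1$ with $v(y)>\frac1p-\frac1{p-1}$. Then $w=\Tr(yz)\in M$ satisfies $v(w-z)>v(z)+\frac1p$. So $v(w)=v(x)/p$ and $w^p\equiv x\bmod p$.

(3)$\Rightarrow$(4). Let $M'$ be a finite extension of $M(\zeta_{p^2})$. Any cyclic extension of degree $p$ of $M'$ is the first layer in the tower of a Kummer cocycle. By (3), the $d_m$ of this tower do not tend to $1$, so they all vanish by Corollary \ref{c:tower}. By Lemma \ref{l:basic}.(5), the field $M(\zeta_{p^2})$ satisfies (2), hence (1).

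(4)$\Rightarrow$(2). Put $M_i=M(\zeta_{p^i})$. As $M_2$ satisfies (2), by additivity it suffices to show that $\delta(M_2|M_1)=0$. Suppose not. Then $M_2|M_1$ has degree $p$, and the number $b\le 1$ from Lemma \ref{l:break} is positive.

Since $M_2$ is perfectoid, every $x\in M_2^\times$ lies in $z^p(1+p\O_{M_2})$ for some $z\in M_2^\times$. It follows that $v(x-N_{M_2|M_1}(z))\ge v(x)+b$. Iterating, we find that $M_1$ is dense in $M_2$, which is absurd.
\end{proof}

\section{Galois cohomology of $C$ via ramification}\label{s:coh}

Throughout this section, $H$ is a closed subgroup of $G$.

\subsection{Additive characters}
We start with two lemmas that translate between small differents and approximate coboundaries.

\begin{lemma}\label{l:average}
Let $\eta\colon H\to1+p^2\Z_p$ be a character, let $c\colon H\to\Z_p(\eta)$ be a cocycle, and let $m$ be an integer with $0\le m\le n_H(c)$. Then there is $b\in C$ with
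\[
v(b)\ge v_H(c)-2,\qquad v_H(c-\partial_\eta b)\ge m-2.
\]
\end{lemma}

\begin{proof}
By Corollary \ref{c:tower}, there is $y\in C^{H_m}$ with trace $1$ in $C^H$ and $v(y)\ge-2$. Put $b=-\sum_\rho c(\rho)\rho(y)$, where $\rho$ runs through representatives of $H/H_m$. Then
\[
\eta(\sigma)\sigma(b)=-\sum_\rho\big(c(\sigma\rho)-c(\sigma)\big)\sigma\rho(y)=c(\sigma)-\sum_\rho c(\sigma\rho)\,\sigma\rho(y).
\]
As $c$ is constant modulo $p^m$ on each coset $\rho H_m$, the right hand side differs from $c(\sigma)+b$ by an element of valuation at least $m-2$.
\end{proof}

\begin{lemma}\label{l:trace}
Let $\psi\colon H\to\Z/p^m$ be a surjective character with kernel $H'$. Let $r\le m$, and suppose that there is $a\in C$ with $\psi\equiv\partial a$ modulo elements of valuation at least $r$. Then $\delta(H/H')\le m-r+2$.
\end{lemma}

\begin{proof}
By Ax' theorem there is $a'\in C^{H'}$ with $v(a-a')\ge r-2$. Choose $\gamma$ with $\psi(\gamma)=1$. Then $1-(\gamma a'-a')$ has valuation at least $r-2$ and trace $p^m$.
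\end{proof}

For a cocycle $c\colon H\to C$, we define the valuation of its cohomology class by
\[
w_H(c):=\sup_{a\in C}v_H(c-\partial a).
\]
Then $p^{-w_H}$ is a seminorm on the $C^H$-vector space of cocycles. We have $w_H(c)=\infty$ if and only if $c$ is a uniform limit of coboundaries.

\begin{proposition}\label{p:sen}
For every character $\psi\colon H\to\Q_p$, we have
\[
n_H(\psi)-2\le w_H(\psi)\le n_H(\psi)+3.
\]
In particular, $w_H(\psi)=\infty$ if and only if $\delta(H/\ker\psi)=0$.
\end{proposition}

\begin{proof}
We may assume that $\psi$ has image $\Z_p$. The first inequality is Lemma \ref{l:average}. If $v_H(\psi-\partial a)\ge r$, then for large $m$, Lemma \ref{l:trace} and Corollary \ref{c:tower} give
\[
r-2\le m-\delta(H/H_m)=\sum_{i<m}(1-d_i)\le n_H(\psi)+1.\qedhere
\]
\end{proof}

Proportionality of two classes can also be tested by a vanishing statement.

\begin{lemma}\label{l:dep}
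Let $\psi,\psi_0\colon H\to\Q_p$ be characters with $w_H(\psi_0)<\infty$, and let $J=\ker\psi_0$. Then $w_J(\psi)=\infty$ if and only if $w_H(\psi-\lambda\psi_0)=\infty$ for some $\lambda\in C^H$.
\end{lemma}

\begin{proof}
The ``if'' direction follows by restriction. For the converse we may assume that $\psi_0$ has image $\Z_p$. Choose $\gamma$ with $\psi_0(\gamma)=1$.

Given $r$, let $a\in C$ be such that $c=\psi-\partial a$ satisfies $v_J(c)\ge r$. For $\sigma\in J$ we have
\[
\sigma c(\gamma)-c(\gamma)=\gamma c(\gamma^{-1}\sigma\gamma)-c(\sigma).
\]
So by Ax' theorem, there is an element $x$ in some finite layer $M'$ of the $\Z_p$-extension cut out by $\psi_0$ with $v(c(\gamma)-x)\ge r-2$. Write $x=\lambda_r+(\gamma-1)a'$ with $\lambda_r\in C^H$ and $a'\in M'$.

The cocycle $c-\partial a'-\lambda_r\psi_0$ has valuation at least $r-2$ on $J$ and at $\gamma$, hence on all of $H$. Thus $w_H(\psi-\lambda_r\psi_0)\ge r-2$. Since $w_H(\psi_0)<\infty$, the $\lambda_r$ converge as $r\to\infty$, and their limit has the required property.
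\end{proof}

\subsection{Twisted cocycles}
The following variant is needed only for Theorem \ref{t:anab}. Its first two parts are versions of Tate's results \cite[\S3]{Tate}.

\begin{proposition}\label{p:twist}
Let $\eta\colon H\to1+p^2\Z_p$ be a character with $n_H(\log\eta)<\infty$.
\begin{enumerate}
\item For $x\in C^\times$ we have $v_H(\partial_\eta x)\le v(x)+n_H(\log\eta)+3$.
\item If $C^{\ker\eta}$ is perfectoid, then every cocycle $H\to C(\eta)$ equals $\partial_\eta a$ for a unique $a\in C$.
\item Let $a\in C^\times$ be such that $c=\partial_\eta a$ takes values in $\Q_p$. Then for all sufficiently small open subgroups $U\subseteq H$,
\[
\big|v(a)-\big(n_U(c)-n_U(\log\eta)\big)\big|\le6.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Put $r=v_H(\partial_\eta x)-v(x)$. We may assume that $r\ge2$. Taking the logarithm of $\eta(\sigma)\sigma(x)/x$ gives $v_H(\log\eta+\partial\log x)\ge r$. Now apply Proposition \ref{p:sen}.

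(2) Uniqueness follows from (1). Since $M_\infty=C^{\ker\eta}$ is perfectoid, we have $H^1(\ker\eta,C)=0$, see e.g.\ \cite[Proposition 8.8]{Scholze}. So it suffices to show that $\eta(\gamma)\gamma-1$ is surjective on $M_\infty$, where $\gamma$ is a topological generator of $H/\ker\eta\cong\Z_p$.

For $x\in M_\infty$ we have $v_H(\partial_\eta x)=v(\eta(\gamma)\gamma x-x)$. By (1), the operator is therefore injective with closed image. It is then bijective on each finite layer, by dimension, and the union of these layers is dense.

(3) Let $U$ be so small that $v_U(c)\ge\max(0,v(a)+3)$ and $v_U(\log\eta)\ge6$. Put $n=n_U(c)$ and $N=n_U(\log\eta)$. Then $6\le N<\infty$ by Corollary \ref{c:tower}.

For each integer $0\le m\le n$, Lemma \ref{l:average} gives $b$ with $v(b)>v(a)$ and $v_U(\partial_\eta(a-b))\ge m-2$. By (1), this forces
\[
n\le v(a)+N+5.
\]

For the opposite bound, apply Lemma \ref{l:average} to the character $\log\eta$. We get $e\in C$ with $v(e)\ge4$ and $v_U(\log\eta-\partial e)\ge N-2$. Then $z=\exp(e)$ satisfies $z\equiv1\bmod p^4$ and $v(\sigma(z)/z-\eta(\sigma))\ge N-2$ for $\sigma\in U$. Consequently
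\[
v_U\big(\partial(az)-zc\big)\ge v(a)+N-2.
\]
Suppose that $n\le v(a)+N-6$, and consider the tower $(U_m)$ of $c|_U$. The map $p^{-n}c\colon U_n\to\Z/p^4$ is a character, and it is surjective as $d_n>0$. By the last display, it is congruent to $\partial(p^{-n}az)$ modulo $p^4$. So Lemma \ref{l:trace} gives $d_n+\dots+d_{n+3}\le2$. But this sum is at least $3$ by Corollary \ref{c:tower}, a contradiction.
\end{proof}

\section{Morphisms of diamonds}\label{s:diam}

\subsection{The case of fields}
Recall that an $S$-point of $\Spd(K)$ is an untilt $S^\sharp$ together with a map $S^\sharp\to\Spa(K,\O_K)$, and that $\Spa(C^\flat)\to\Spd(K)$ is a pro-\'etale $G_K$-torsor \cite[\S15]{Scholze}.

\begin{proof}[Proof of Theorem \ref{t:hom}]
Put $F=C_L^\flat$. The morphism $f$ is determined by its restriction to $\Spa(F)$. This restriction consists of an untilt $C'$ of $F$, whose ideal in $W(\O_F)$ is $G_L$-stable, and an embedding $K\to C'^{G_L}$.

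As $C'$ is algebraically closed, the embedding extends to $C_K\to C'$. The action of $G_L$ preserves the image, so we obtain a continuous homomorphism $\alpha\colon G_L\to G_K$. Tilting gives an $\alpha$-equivariant embedding $C_K^\flat\subseteq F$. In particular, we can regard the element $\epsilon\in C_K^\flat$ as an element of $F$, on which $G_L$ acts through $\eta:=\chi\circ\alpha$.

We write $x\mapsto x^\sharp$ for the sharp map of the \emph{other} untilt $C_L$, and consider
\[
\ell\colon F^\times\to C_L,\qquad \ell(x)=\log(x^\sharp).
\]
This is a $G_L$-equivariant homomorphism, and it is $\Z_p$-linear on $1+\m_F$. The two alternatives of the theorem correspond to the vanishing and the non-vanishing of $\ell(\epsilon)$.

\subsubsection*{Step 1: The case $\ell(\epsilon)=0$}
Here $\epsilon^\sharp$ is a $p$-power root of unity. Since $\epsilon\ne1$, there is $m\in\Z$ such that $\epsilon^{p^m}$ is a system $(1,\zeta_p,\dots)$ of primitive roots of unity in $C_L$.

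The ideal of $C'$ is generated by Fontaine's element $\xi=([\epsilon]-1)/([\epsilon^{1/p}]-1)$, and for the same reason the ideal of $C_L$ is generated by $\varphi^m(\xi)$. After composing $f$ with a power of $\varphi$, we thus have $C'=C_L$ as untilts. Then $f=\Spd(j)$ for the embedding $j\colon K\to C_L^{G_L}=L$.

The uniqueness in (1) holds because $\varphi^\Z$ acts freely on the untilts of $F$ in characteristic $0$.

\subsubsection*{Step 2: The case $\ell(\epsilon)\ne0$, cyclotomic part}
All logarithmic differents are now computed in $G_L$. We claim that $\delta(G_L/\ker\eta)=0$.

From $\sigma\ell(\epsilon)=\eta(\sigma)\ell(\epsilon)$ we get $\log\eta=\partial(\log\ell(\epsilon))$. So $\delta(G_L/\ker\log\eta)=0$ by Proposition \ref{p:sen}. By Lemma \ref{l:basic}.(4), it remains to see that $\delta(\ker\log\eta/\ker\eta)=0$.

The index is prime to $p$, unless $p=2$ and the quotient has order $2$ and acts by $\epsilon\mapsto\epsilon^{-1}$. In that case, the units $z_k=(\epsilon^{1/2^k})^\sharp$ are fixed by $\ker\eta$ and have trace
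\[
z_k+z_k^{-1}\equiv\big((\epsilon+\epsilon^{-1})^{1/2^k}\big)^\sharp\bmod 2 .
\]
As $\epsilon+\epsilon^{-1}\neq0$, the valuation of this trace tends to $0$. This proves the claim.

\subsubsection*{Step 3: The case $\ell(\epsilon)\ne0$, Kummer part}
Let $U'\subseteq U$ be a step with $\ker\alpha\subseteq U'$ and $U$ open in $\ker\eta$. Then $\alpha(U')\subseteq\alpha(U)$ is a step in $G_K$, and $C_K^{\alpha(U)}$ contains $\mu_{p^\infty}$. So this step is obtained by adjoining a $p$-th root of some non-zero $u\in C_K^{\alpha(U)}$.

Choose a system $u^\flat\in C_K^\flat\subseteq F$ of $p$-power roots of $u$. Define $\psi\colon U\to\Z_p$ by $\sigma u^\flat=\epsilon^{\psi(\sigma)}u^\flat$. This is a character with $\psi^{-1}(p\Z_p)=U'$. Since $U$ fixes $\ell(\epsilon)$, applying $\ell$ gives
\[
\psi=\partial\big(\ell(u^\flat)/\ell(\epsilon)\big).
\]
Hence $\delta(U/U')=0$ by Proposition \ref{p:sen}.

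By Lemma \ref{l:basic}.(5) and (4), we conclude that $\delta(G_L/\ker\alpha)=0$. In other words, $M=\Lb^{\ker\alpha}$ is almost tame over $L$. The map $\Spa(F)\to\Spa(C_K^\flat)=\Spd(C_K)$ is invariant under $\ker\alpha$, so it descends to $\Spd(\widehat M)$. This proves (2).

\subsubsection*{Step 4: Discrete valuations}
Suppose that (2) holds. Then a pseudo-uniformiser of $C_K^\flat$ gives a $G_M$-invariant pseudo-uniformiser $\varpi\in F$. All the elements $(\varpi^{1/p^k})^\sharp$ lie in $\widehat M$, so the value group of $M$ contains a non-zero $p$-divisible subgroup.

If $L$ is discretely valued, then a finite extension of $L$ with $\delta=0$ contains an integral element of trace $1$, and is therefore tamely ramified. So all ramification indices in $M|L$ are prime to $p$. Hence (2) cannot hold.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:iso}]
Injectivity follows from the uniqueness in Step 1. Let $f\colon\Spd(L)\to\Spd(K)$ be an isomorphism. Replacing $f$ by its inverse if necessary, we may assume that $L$ is not perfectoid.

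Suppose that alternative (2) of Theorem \ref{t:hom} holds. Every finite \'etale cover of $\Spd(L)$ is pulled back from $\Spd(K)$, so it splits over $\Spd(\widehat M)$. Hence $M=\Lb$, and $L$ is perfectoid by Proposition \ref{p:perf}. This is a contradiction.

Thus $f=\varphi^n\circ\Spd(j)$. Now $\Spd(j)$ is an isomorphism over $\Spd(\Q_p)$, so it induces an isomorphism on global sections of the untilted structure sheaves. By Ax' theorem, this isomorphism is $j\colon K\to L$.

The last assertion follows because $\Spd(K)=\Spa(K^\flat)$ for $K$ perfectoid.
\end{proof}

\subsection{The case of rigid spaces}

\begin{proof}[Proof of Theorem \ref{t:rigid}]
Let $s\colon Y^\diamond\to\Spd(\Q_p)$ be the structure morphism, and let $s'$ be the composite of $f$ with the structure morphism of $X^\diamond$. Let $Z_n\subseteq|Y|$ be the set of points at which $s'=\varphi^ns$. These sets are pairwise disjoint.

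We claim that they form a locally finite family of closed subsets. This can be checked on an affinoid perfectoid cover $\Spa(R,R^+)$ of the diamond of an affinoid open. There $s'$ and $\varphi^ns$ are given by primitive elements $\xi'$ and $\xi_n$ of $W(R^+)$, where the $\xi_n$ are the Frobenius translates of $\xi_0$. The set $Z_n$ is the vanishing locus of $\xi'$ on the untilt defined by $\xi_n$, so it is closed. On $Z_n$, the reductions of $\xi'$ and $\xi_n$ modulo $p$ have the same absolute value. These reductions are pseudo-uniformisers of $R$, so by quasi-compactness this can happen for only finitely many $n$.

Next we show that $\bigcup_nZ_n$ is dense. For a rank one point $y\in Y$ with image $x\in X$, the map $f$ induces $\Spd(k(y))\to\Spd(k(x))$, where $k(-)$ denotes the completed residue field. This is an isomorphism if $f$ is one.

If $L$ is discretely valued, then every classical point lies in some $Z_n$ by Theorem \ref{t:hom}. In the other case, every non-empty affinoid open of $Y$ has a finite surjection onto a polydisc of positive dimension. Let $y$ lie above the Gauss point. The residue field of $k(y)$ is a function field of positive dimension in characteristic $p$, hence imperfect. So $k(y)$ is not perfectoid, and $y$ lies in some $Z_n$ by Theorem \ref{t:iso}.

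Since $Y$ is connected, it follows that $|Y|=Z_n$ for a unique $n$. A function on a perfectoid space that vanishes at every point is zero, so $\varphi^{-n}f$ is a morphism over $\Spd(\Q_p)$.

If it maps an affinoid open $\Spa(B,B^\circ)\subseteq Y$ into $\Spa(A,A^\circ)\subseteq X$, it therefore induces a ring map
\[
A\to H^0(\Spd(B,B^\circ)_v,\O)=B.
\]
The equality holds by seminormality \cite[Theorem 8.2.3]{KL}. This map sends $A^\circ$ into the bounded subring $B^\circ$, so it is continuous. These maps glue to the unique morphism $g$ with $g^\diamond=\varphi^{-n}f$.
\end{proof}

\section{Reconstruction of the field from its ramification}\label{s:anab}

In this section we prove Theorem \ref{t:anab}. We identify $G=G_K$ with $G_L$ via $\alpha$, so that $G$ acts on both $C=C_K$ and $C'=C_L$. Invariants computed in $C'$ carry a prime, and $\chi$ is the cyclotomic character of $K$.

\subsection{Preparations}
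The hypothesis on the distortion enters only through the following lemma.

\begin{lemma}\label{l:transfer}
There is a constant $A$ such that for every closed subgroup $H\subseteq G$:
\begin{enumerate}
\item The field $C^H$ is perfectoid if and only if $C'^H$ is.
\item For every $\eta\colon H\to1+p^2\Z_p$ and every cocycle $c\colon H\to\Q_p(\eta)$, the levels $n_H(c)$ and $n'_H(c)$ are both infinite or differ by at most $A$.
\item For every character $\psi\colon H\to\Q_p$, the numbers $w_H(\psi)$ and $w'_H(\psi)$ are both infinite or differ by at most $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\nu>0$ with $\mathrm{dist}(\alpha)\le1-2\nu$. For open steps, $\delta<\nu$ implies $\delta'<1-\nu$. By Lemma \ref{l:basic}.(3) and (2), the same is true for all steps. It is also true with $\delta$ and $\delta'$ interchanged.

Now (1) follows from condition (3) of Proposition \ref{p:perf}. Part (2) follows from the last assertion of Corollary \ref{c:tower}. Part (3) follows from (2) and Proposition \ref{p:sen}, after enlarging $A$.
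\end{proof}

These conclusions are symmetric in $K$ and $L$. They are also inherited when $(G,K,L)$ is replaced by $(H,C^H,C'^H)$.

We will construct maps $C\to C'$ on dense subspaces first. Their density will come from the next lemma.

\begin{lemma}\label{l:colmez}
Let $d\colon\O_{\Kb}\to\Omega$ be a derivation into an $\O_{\Kb}$-module in which every element is killed by a power of $p$. Then the image of $d$ is a submodule, and it equals $d(p^k\O_{\Kb})$ for every $k\ge1$.
\end{lemma}

\begin{proof}
We first show that $\ker d$ is $p$-adically dense. Let $a\in\O_{\Kb}$ with $p^r\,da=0$, let $k\ge1$ and $m>k+r$, and let $y$ solve $y^{p^m}+p^ky=a$. Then
\[
p^k\big(1+p^{m-k}y^{p^m-1}\big)dy=da,
\]
so $p^{k+r}dy=0$. Hence $a'=y^{p^m}$ satisfies $da'=0$ and $a'\equiv a\bmod p^k$.

Now $da=d(a-a')$ with $a-a'\in p^k\O_{\Kb}$. Moreover $a\,db=d(a'b)$ as soon as $p^k\,db=0$.
\end{proof}

\subsection{Fields containing $\mu_{p^\infty}$}

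\begin{proposition}\label{p:geom}
Assume that the conclusions of Lemma \ref{l:transfer} hold, that $K$ is not perfectoid, and that $\mu_{p^\infty}\subseteq K$. Then there is a $G$-equivariant embedding of valued fields $C\to C'$. Moreover, the identity is the only $G$-equivariant endomorphism of the valued field $C$.
\end{proposition}

\begin{proof}
Letting $U$ run through the open subgroups of $G$, put
\[
\Lambda=\varinjlim_U\Hom(U,\Q_p),\qquad\calH=\varinjlim_U\,Z^1(U,C)/\{c\mid w_U(c)=\infty\}.
\]
Then $\calH$ is a $\Kb$-vector space with a semilinear action of $G$, and there is an equivariant map $h\colon\Lambda\to\calH$. In the same way we have $h'\colon\Lambda\to\calH'$, where $\calH'$ is an $\Lb$-vector space.

By Lemma \ref{l:transfer}.(3), the maps $h$ and $h'$ have the same kernel. Suppose that $h(\psi)=\lambda h(\psi_0)\ne0$ with $\lambda\in\Kb$. Apply Lemma \ref{l:dep} on both sides to a small open subgroup $U$, and Lemma \ref{l:transfer}.(3) to $U\cap\ker\psi_0$. We find $\lambda'\in\Lb$ with
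\begin{equation}\label{e:ratio}
h'(\psi)=\lambda'h'(\psi_0),\qquad|v(\lambda)-v(\lambda')|\le2A.
\end{equation}
The estimate holds because $v(\lambda)=w_U(\psi)-w_U(\psi_0)$, and likewise for $\lambda'$. The same is true with $h$ and $h'$ interchanged.

\subsubsection*{Step 1: A derivation}
For $f\in\Kb$, choose a lift $\tilde f\in\BdR/t^2$, and let $Df\in\calH$ be the class of the cocycle $\sigma\mapsto(\sigma\tilde f-\tilde f)/t$ on the stabiliser of $f$. As $\BdR/t^2$ is a square-zero extension of $C$, the map $D\colon\Kb\to\calH$ is an equivariant derivation.

For $u\in\Kb^\times$, let $\kappa_u\in\Lambda$ be the Kummer character, given by $\sigma u^\flat=\epsilon^{\kappa_u(\sigma)}u^\flat$. The lift $[u^\flat]$ shows that $Du=u\,h(\kappa_u)$. Since $K$ is not perfectoid, some open step has $\delta>0$. It is the first layer in the tower of some $\kappa_u$. By Corollary \ref{c:tower} and Proposition \ref{p:sen}, we have $h(\kappa_u)\neq0$. Therefore $D\ne0$.

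Define an additive equivariant map
\[
\kappa\colon\Kb\to\Lambda,\qquad\kappa(f)=p^{-k}\kappa_{\exp(p^kf)}\quad(k\gg0).
\]
For $u=\exp(p^kf)$, the element $p^{-k}\log[u^\flat]$ is a lift of $f$. This shows that $D=h\circ\kappa$. We put
\[
D':=h'\circ\kappa\colon\Kb\to\calH'.
\]
This map is additive and equivariant, and it has the same kernel as $D$. By \eqref{e:ratio}, two vectors $Df,Dg$ are linearly independent if and only if $D'f,D'g$ are. In this case we call $f$ and $g$ \emph{independent}.

\subsubsection*{Step 2: The case that there is no independent pair}
Since $\Kb|K$ is separable algebraic, $D$ is non-zero on $K$. Choose $x\in\O_K$ with $Dx\ne0$, and write $Df=\dot f\cdot Dx$. Then $f\mapsto\dot f$ is a derivation of $\Kb$ with $\dot x=1$. Let $W\subseteq\Kb$ be its image, which is a $\Q$-vector space.

Lemma \ref{l:colmez}, applied with $\Omega=\Kb/p^m\O_{\Kb}$, shows that $\O_{\Kb}\subseteq W+p^m\O_{\Kb}$ for all $m$. So $W$ is dense in $C$.

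Define $\iota\colon W\to\Lb$ by $D'f=\iota(\dot f)D'x$. This is well-defined, additive and equivariant, and $\iota(1)=1$. By \eqref{e:ratio}, it extends to a continuous additive map $\iota\colon C\to C'$, which is automatically $\Q_p$-linear.

To see that $\iota$ is multiplicative, let $f,\lambda\in\Kb$. On a small open subgroup fixing $\lambda$, the cocycle $\kappa(f)-\dot f\kappa(x)$ is a uniform limit of coboundaries $\partial a_i$. We multiply by $\lambda$ and apply $\iota$. Since $\kappa(f)$ and $\kappa(x)$ take values in $\Q_p$, we get
\[
\iota(\lambda)\kappa(f)-\iota(\lambda\dot f)\kappa(x)=\lim_i\partial\,\iota(\lambda a_i).
\]
Thus $\iota(\lambda)D'f=\iota(\lambda\dot f)D'x$, that is, $\iota(\lambda\dot f)=\iota(\lambda)\iota(\dot f)$. By density, $\iota$ is a homomorphism of fields. Being continuous, it preserves $v$.

\subsubsection*{Step 3: The case that there is an independent pair}
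Now the preimage under $D$ of any line in $\calH$ is a proper $\Q$-subspace of $\Kb$. Finitely many translates of such subspaces never cover $\Kb$, so we can choose elements outside any given finite collection of them. We call such a choice \emph{generic}.

If $Df\neq0$, then $D(f^2)=2f\,Df$. So by \eqref{e:ratio} we can define $\iota(f)\in\Lb$ by
\[
D'(f^2)=2\iota(f)D'f,
\]
and we have $|v(\iota f)-v(f)|\le2A$.

Let $f,g$ be independent. Apply $D'$ to $(f+g)^2+(f-g)^2=2f^2+2g^2$ and compare the coefficients of $D'f$ and $D'g$. This gives
\[
\iota(f+g)+\iota(f-g)=2\iota(f),\qquad\iota(f+g)-\iota(f-g)=2\iota(g).
\]
Hence $\iota(f+g)=\iota(f)+\iota(g)$. Applying $D'$ to $2fg=(f+g)^2-f^2-g^2$ then yields
\begin{equation}\label{e:leibniz}
D'(fg)=\iota(f)D'g+\iota(g)D'f.
\end{equation}

If $Df=0$, we put $\iota(f)=\iota(f+g)-\iota(g)$ for any $g$ with $Dg\ne0$. This does not depend on $g$. Indeed, for independent $g_1,g_2$ we have
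\[
\iota(f+g_1)+\iota(g_2)=\iota(f+g_1+g_2)=\iota(f+g_2)+\iota(g_1),
\]
and any two choices of $g$ are both independent of a generic third.

For every $f\in\Kb$, we now have $\iota(f+g)=\iota(f)+\iota(g)$ for generic $g$. Expanding $\iota(f_1+f_2+g)$ in two ways shows that $\iota$ is additive on $\Kb$. So both sides of \eqref{e:leibniz} are biadditive. Writing $f$ and then $g$ as differences of generic elements, we see that \eqref{e:leibniz} holds for all $f,g$.

Computing $D'(fge)$ in two ways gives
\[
\big(\iota(fg)-\iota(f)\iota(g)\big)D'e=\big(\iota(ge)-\iota(g)\iota(e)\big)D'f.
\]
For generic $e$ we have $D'e\notin\Lb\cdot D'f$, so $\iota(fg)=\iota(f)\iota(g)$. Thus $\iota\colon\Kb\to\Lb$ is a homomorphism of fields, and it is equivariant by construction.

If $Df\ne0$, then the bound $|v(\iota f^m)-v(f^m)|\le2A$ for all $m\geq1$ shows that $v(\iota f)=v(f)$. Every element of $\Kb^\times$ is a quotient of two such elements. So $\iota$ preserves $v$ and extends to $C$.

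\subsubsection*{Step 4: Endomorphisms}
Let $j$ be an equivariant endomorphism of $C$. It preserves $\Kb$, and $j(\epsilon)=\epsilon^a$ for some $a\in\Z_p^\times$. Therefore $\kappa_{j(u)}=a\kappa_u$, and so $D\circ j=aD$. Applying this to $f^2$ gives $j(f)Df=f\,Df$. Hence $j$ fixes every $f$ with $Df\ne0$. These elements generate $\Kb$ additively, so $j$ is the identity.
\end{proof}

\subsection{Fields with perfectoid cyclotomic extension}

\begin{proposition}\label{p:arith}
Assume that the conclusions of Lemma \ref{l:transfer} hold, that $K$ is not perfectoid, and that $C^{\ker\chi}$ is perfectoid. Then both conclusions of Proposition \ref{p:geom} hold.
\end{proposition}

\begin{proof}
Let $G_0=\chi^{-1}(1+p^2\Z_p)$. If $n_{G_0}(\log\chi)$ were infinite, then $\delta(G_0/\ker\chi)=0$. By Lemma \ref{l:basic}.(4) and Proposition \ref{p:perf}, the field $K(\zeta_{p^2})$ would be perfectoid, and hence so would $K$. So this level is finite.

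By Lemma \ref{l:transfer}, the level $n'_{G_0}(\log\chi)$ is finite too, and $C'^{\ker\chi}$ is perfectoid. Thus Proposition \ref{p:twist} applies with $\eta=\chi$ to all open subgroups of $G_0$, acting on either $C$ or $C'$. Consider the $\Q_p$-vector space
\[
W=\{x\in C\mid\partial_\chi x\text{ takes values in }\Q_p\text{ on some open subgroup}\}.
\]

\subsubsection*{Step 1: $W$ is dense in $C$}
The kernel of $\BdR/t^2\to C$ is $Ct\cong C(\chi)$. By Proposition \ref{p:twist}.(2), every $f\in\Kb$ has a unique lift $s(f)\in\BdR/t^2$ with open stabiliser. By uniqueness, $s$ is a ring homomorphism.

Let $B^+\subseteq\BdR/t^2$ be the image of $W(\O_{C^\flat})$. Then $T=B^+\cap Ct$ is a free $\O_C$-module of rank one. For $f\in\O_{\Kb}$, choose a lift $\tilde f\in B^+$ and put
\[
df=\tilde f-s(f)\in Ct/T.
\]
This defines a derivation $d\colon\O_{\Kb}\to Ct/T$.

For $u\in\O_{\Kb}^\times$, write $[u^\flat]=s(u)(1+xt)$. Then $\partial_\chi x$ is the Kummer cocycle of $u^\flat$ on an open subgroup. So $x\in W$, and $du/u=xt$ in $Ct/T$. For $u^\flat=\epsilon^{1/p^m}$ we find $x=p^{-m}$. Hence the image of $d$ generates $Ct/T$ as an $\O_{\Kb}$-module.

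Let $\omega\in Ct/T$ be killed by $p^k$, where $k\geq1$. By Lemma \ref{l:colmez}, we have $\omega=dz$ for some $z\in p^k\O_{\Kb}$. Then $u=1+z$ satisfies $du/u=\omega$. This proves that $Wt+T=Ct$. Multiplying by powers of $p$, we see that $W$ is dense.

\subsubsection*{Step 2: The embedding}
For $x\in W$, Proposition \ref{p:twist}.(2) gives a unique $\iota(x)\in C'$ such that
\[
\partial_\chi\,\iota(x)=\partial_\chi x
\]
as $\Q_p$-valued functions on some open subgroup. The map $\iota\colon W\to C'$ is injective, $\Q_p$-linear and $G$-equivariant, and $\iota(1)=1$. By Proposition \ref{p:twist}.(3) and Lemma \ref{l:transfer}.(2),
\[
|v(\iota x)-v(x)|\le2A+12\qquad\text{for }0\ne x\in W.
\]
So $\iota$ extends to a continuous equivariant linear map $C\to C'$.

Let $\lambda\in\Kb$, $x\in W$ and $c=\partial_\chi x$. On a small open subgroup we have $\partial_\chi(\lambda x)=\lambda c$. Applying $\iota$, we get
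\[
\partial_\chi\,\iota(\lambda x)=\iota(\lambda)c=\partial_\chi\big(\iota(\lambda)\iota(x)\big).
\]
By Proposition \ref{p:twist}.(1), this implies $\iota(\lambda x)=\iota(\lambda)\iota(x)$. By density, $\iota$ is a continuous homomorphism of fields.

Finally, an equivariant endomorphism $j$ of $C$ satisfies $\partial_\chi j(x)=\partial_\chi x$ on an open subgroup, for every $x\in W$. So it is the identity on $W$, and hence on $C$.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{t:anab}]
Suppose first that $K$ is as in Proposition \ref{p:geom} or Proposition \ref{p:arith}. Then there is an equivariant embedding $\iota\colon C\to C'$. In particular, $\chi$ is also the cyclotomic character of $L$. By Lemma \ref{l:transfer}.(1), the field $L$ then satisfies the hypotheses of the same proposition.

So there is also an equivariant embedding $C'\to C$. Both composites are the identity, by the assertion on endomorphisms. Hence $\iota$ is an isomorphism, and the same assertion shows that it is unique.

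In the remaining case, the fixed field $C^N$ of $N=\ker\chi$ is not perfectoid. It contains $\mu_{p^\infty}$, so the argument just given applies to $(N,C^N,C'^N)$. It gives a unique $N$-equivariant isomorphism $\iota\colon C\to C'$. Since $N$ is normal, $\sigma\iota\sigma^{-1}$ is another such isomorphism for every $\sigma\in G$. By uniqueness, $\iota$ is $G$-equivariant. Taking invariants, we obtain $\iota(K)=L$.
\end{proof}

\begin{remark}
Theorem \ref{t:anab} contains Mochizuki's theorem. Let $K$ be discretely valued with perfect residue field and absolute ramification index $e_K$. By Herbrand's theorem and Hilbert's formula for the different, the upper ramification filtration determines $e_K\cdot\delta_K(U/U')$ for every open step. By Proposition \ref{p:perf}, the supremum of these numbers is $e_K$. So an isomorphism of filtered Galois groups has distortion $0$.
\end{remark}

\end{document}
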